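\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=false]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{df}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{set}[thm]{Setup}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\ol}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\NE}{NE}
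\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dv}{div}

\title{\textbf{Anticanonical abundance up to deformation in dimension three}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every compact K\"ahler threefold with nef anticanonical bundle is deformation equivalent to one with semi-ample anticanonical bundle. In the main case, that of a rationally connected threefold $X$ with $-K_X$ nef and not semi-ample, we show that $X$ is a twistor deformation of a Poisson threefold whose anticanonical bundle defines an elliptic fibration.
\end{abstract}

\section{Introduction}

Abundance says that a nef canonical divisor on a threefold is semi-ample. The same statement for the anticanonical divisor is false, already on the blow-up of $\pr^2$ at nine very general points. This failure is the main obstacle to understanding manifolds with nef anticanonical divisor. When $-K_X$ is semi-ample, $X$ is either weak Fano or fibred in manifolds with torsion canonical bundle, and it underlies a klt Calabi--Yau pair. When $-K_X$ is nef and not semi-ample, or \emph{bad}, none of this structure is available.

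For the blow-up at nine points the defect is easy to remove: move the points along the cubic through them until its normal bundle becomes torsion. It is natural to ask whether this is a general phenomenon.

\begin{quote}
\emph{Is every compact K\"ahler manifold with nef anticanonical bundle deformation equivalent to one with semi-ample anticanonical bundle?}
\end{quote}

In this paper we give a positive answer in dimension three. Thus bad anticanonical divisors contribute no new deformation class to the classification of threefolds.

\subsection{Previous work}

By work of Cao and H\"oring \cite{CH} in the projective case, and of Matsumura and Wu \cite{MW} for K\"ahler threefolds, a threefold with nef anticanonical bundle is a flat bundle with rationally connected fibre over a manifold with $c_1=0$. The essential case is therefore the rationally connected one. Its study was begun by Bauer and Peternell.

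\begin{thm}{\rm(\cite[Theorem 2.1]{BP}, see also \cite[Section 1.1]{X2})}\label{BP}
Let $X$ be a smooth projective rationally connected threefold with $-K_X$ nef. If $-K_X$ is not semi-ample, then it has nef dimension $3$, numerical dimension $2$ and Iitaka dimension $1$.
\end{thm}

Xie determined the shape of the anticanonical system in the bad case. We use the following parts of this work.

\begin{thm}{\rm(\cite[Theorem 1.1, Corollary 2.8, Section 3]{X1}, \cite[Theorems 1.2 and 1.4, Lemma 4.2]{X2})}\label{Xie}
Let $X$ be a smooth projective rationally connected threefold with $-K_X$ nef and not semi-ample.
\begin{enumerate}[label=\normalfont(\roman*)]
\item Suppose that $\Fix|{-}K_X|=0$. Then $-K_X\sim 2F$, where $|F|$ is a pencil whose general member is a prime divisor. Moreover $X$ is a quadric fibration over $\pr^1$, or a $\pr^1$-bundle over a smooth rational surface, or the blow-up of a point on a smooth threefold.
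\item Suppose that $\Fix|{-}K_X|\neq0$. After finitely many flops, which preserve the assumptions, there is a fibration $f\colon X\to\pr^1$ with general fibre $F$ such that $|{-}K_X|=A+|kF|$, where $A$ is the fixed divisor and $k\geq2$. The divisor $-K_F$ is effective, nef and not semi-ample.
\item If $X$ has a fibration as in {\rm(ii)} and $F$ is not rational, then $A=2D$ for a prime divisor $D$ with $K_X|_D\sim0$.
\end{enumerate}
\end{thm}

In cases (i) and (iii), Xie describes the threefolds explicitly. The case where $F$ in (ii) is rational is left open in \cite{X2}.

Our deformations come from Poisson geometry. Hitchin \cite{Hit} showed that the contraction of a holomorphic Poisson bivector with a K\"ahler class is tangent to a small deformation; see also \cite{Gua}. He also observed that the periods vary linearly, and that on a surface the deformation fixes the anticanonical curve and in general moves its normal bundle. Formal deformations of this kind attached to a line bundle are Kaledin's twistor deformations \cite{Kal}. Namikawa \cite{Nam} used their local triviality to compare the two sides of a symplectic flop, and we borrow this idea in Lemma \ref{flopback}. The relation between periods and line bundles on an anticanonical curve is classical, see \cite{Loo,Sak,Fri}. For $K$-trivial varieties, the complementary problem of whether a given fibration survives under deformation is treated in \cite{BDF}.

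\subsection{Main results and organisation of the paper}

Two compact complex manifolds are \emph{deformation equivalent} if they are joined by a finite chain of smooth proper families over connected bases.

\begin{thm}\label{main}
Let $X$ be a compact K\"ahler manifold of dimension three with $-K_X$ nef. Then $X$ is deformation equivalent, through K\"ahler manifolds, to a threefold with semi-ample anticanonical bundle. If $X$ is projective, all members of the deformations can be taken projective.
\end{thm}

For rationally connected threefolds one family suffices, and it has a very particular form. Twistor families are defined in Definition \ref{deftw}.

\begin{thm}\label{mainRC}
Let $X$ be a smooth projective rationally connected threefold with $-K_X$ nef and not semi-ample. Then there are a disc $T\subset\C$ centred at $0$, a point $\tau_0\in T$ and a smooth projective family $\cX\to T$ with $X_0\simeq X$ such that:
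\begin{enumerate}[label=\normalfont(\roman*)]
\item $-K_{X_\tau}$ is nef for every $\tau\in T$;
\item $-K_{X_{\tau_0}}$ is semi-ample and defines an elliptic fibration over a surface;
\item $\cX$ is a twistor family for a non-zero Poisson structure on $X$.
\end{enumerate}
\end{thm}

The elliptic fibration is not required to have a section. The theorem includes the case left open in \cite{X2}, and it reduces the classification of threefolds with nef anticanonical bundle, up to deformation, to the semi-ample case. By Yau's theorem and Bertini's theorem we obtain the following.

\begin{cor}
Every compact K\"ahler threefold with nef anticanonical bundle is deformation equivalent to a threefold $X'$ which has a K\"ahler metric of non-negative Ricci curvature and a $\Q$-divisor $\Delta\geq0$ with $(X',\Delta)$ klt and $K_{X'}+\Delta\sim_\Q0$. In particular, its underlying smooth manifold has a Riemannian metric of non-negative Ricci curvature.
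\end{cor}

We do not settle the question above in higher dimension, apart from the case covered by Proposition \ref{flat}. Dimension three enters through Theorems \ref{BP} and \ref{Xie}, and through the absence of flips on smooth threefolds.

\medskip
\noindent{\bf Plan.}
The failure of semi-ampleness is measured by a period on each member of the pencil $|F|$. We show that these periods form a meromorphic $1$-form on $\pr^1$ with controlled poles. This form defines a Poisson structure on $X$ for which the period equals $1$ on every general member. In a twistor family the period is an affine function of the parameter, so it vanishes on all general members at one and the same time $\tau_0$.

There is no reason for $\tau_0$ to be small, so a local deformation is not enough. We prove that twistor families lift along proper Poisson morphisms for all time. After some flops, $X$ has a contraction onto a variety whose twistor family is a product, and this gives a family over the whole of $\C$. Finally we undo the flops in the family.

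Section \ref{sec:prelim} contains the results on twistor families and periods. Theorem \ref{mainRC} is proved in Section \ref{sec:RC}, and Theorem \ref{main} in Section \ref{sec:nonRC}.

\section{Preliminary}\label{sec:prelim}

\subsection{Notation and terminology}

We work over $\C$ and follow \cite{KM} for the Minimal Model Program. Ambient complex spaces are reduced. Holomorphic vector fields on complex spaces have local flows \cite{Kau}.

A \emph{Poisson space} is a complex space whose structure sheaf has a Poisson bracket $\{\,,\}$. A closed analytic subset is \emph{Poisson} if all local Hamiltonian vector fields $\{u,\cdot\}$ are tangent to it; it then inherits a bracket. If $h\colon X\to Z$ is proper with $h_*\ol_X=\ol_Z$, a bracket on $X$ induces one on $Z$ for which $h$ is a Poisson morphism.

A non-zero bracket on a smooth connected surface $S$ is a section of $\ol_S(-K_S)$. We write $C$ for its divisor and $\sigma$ for the holomorphic $2$-form on $S\setminus C$ defined by $du\wedge dw=\{u,w\}\sigma$. The \emph{period} of a class $\gamma\in H^2_c(S\setminus C,\Z)$ is $\int_{S\setminus C}\gamma\wedge\sigma$.

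\subsection{Twistor families}

\begin{df}\label{deftw}
Let $T\subset\C$ be open. A twistor family over $T$ consists of a Poisson space $\cY$, a holomorphic map $\tau\colon\cY\to T$ with $\{\tau,\cdot\}=0$, a line bundle $\cN$ on $\cY$, and a vector field $\xi_a$ for each local frame $a$ of $\cN$. We require that the $\xi_a$ be compatible with restriction, preserve the bracket, and satisfy
\begin{equation}\label{eq:tw}
\xi_a(\tau)=1,\qquad \xi_{ga}=\xi_a+\{\log g,\cdot\}\quad\text{for every local unit } g.
\end{equation}
The family is proper if $\tau$ is proper. A morphism $h\colon\cY\to\cZ$ of twistor families is a Poisson morphism over $T$ with $\cN_\cY=h^*\cN_\cZ$, such that $\xi_{h^*a}$ lifts $\xi_a$ for every $a$.
\end{df}

We write $Y_s$ for the fibre over $s\in T$. The flow of $\xi_a$ identifies $\cY$, locally, with the product of a fibre and a disc.

Suppose that $\cY\to\C$ is smooth and proper. Patching the $\xi_a$ by a partition of unity and integrating along the segment $[0,s]$ gives a diffeomorphism
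\begin{equation}\label{eq:triv}
\Phi_s\colon Y_0\to Y_s .
\end{equation}
If $\mathcal W\subset\cY$ is a closed analytic subset to which all $\xi_a$ are tangent, then the patched vector field preserves the ideal of smooth functions generated by the equations of $\mathcal W$. Hence $\Phi_s(W_0)=W_s$. This applies to the zero set of the bracket, and to the image of any proper morphism of twistor families.

Our starting point is the following pair of examples.

\begin{lem}\label{product}
Let $Z$ be a compact Poisson space and $N$ a line bundle on $Z$. Assume that the bracket is zero, or that $Z$ is smooth and $N=\ol_Z(K_Z)$. Then $Z\times\C$, with the constant bracket and the pull-back of $N$, is in a natural way a twistor family.
\end{lem}

\begin{proof}
In the first case put $\xi_a=\partial_\tau$. In the second case a frame $a$ is a relative volume form, and we use the modular vector field of \cite{Wei}, defined by $m_a(u)=\dv_a\{u,\cdot\}$. It is a derivation because the bracket is skew. It preserves the bracket because $\dv[v,w]=v(\dv w)-w(\dv v)$. Finally $m_{ga}(u)=m_a(u)+\{u,\log g\}$, so $\xi_a=\partial_\tau-m_a$ satisfies \eqref{eq:tw}.
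\end{proof}

\begin{prop}\label{lift}
Let $\cZ\to\C$ be a proper twistor family and $h\colon Y\to Z_0$ a proper Poisson morphism. Then $h$ extends to a proper morphism of twistor families $\cY\to\cZ$ over the whole of $\C$. The extension is unique up to a unique isomorphism. Locally on $\cZ$, it is the product of its restriction to a fibre with a disc.
\end{prop}

\begin{proof}
{\em Step 1.} Let $\Delta\subset\C$ be open and convex. An \emph{$a$-tube} over $\Delta$ is an open set $\cU\subset\tau^{-1}(\Delta)$ on which the frame $a$ is defined, and which the flow of $\xi_a$ identifies with $U_s\times\Delta$ for $s\in\Delta$. We call the sets $\{z\}\times\Delta$ trajectories. We claim:
\begin{itemize}
\item[$(*)$] every proper Poisson morphism $h\colon Y\to U_s$ extends to a proper morphism of twistor families $\cY\to\cU$, uniquely up to a unique isomorphism.
\end{itemize}
For existence, take $Y\times\Delta$ with the constant bracket, put $\xi_{h^*a}=\partial_\tau$, and define the other vector fields by \eqref{eq:tw}. Since $h$ is Poisson, $\xi_{h^*(ga)}$ lifts $\xi_{ga}$. Conversely, on any extension, properness implies that the flow of $\xi_{h^*a}$ exists as long as that of $\xi_a$. This flow identifies the extension with the one just built, and isomorphisms must commute with it.

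\medskip
{\em Step 2.} Fix $s_0\in\C$ and a distance on $\cZ$. Since $Z_{s_0}$ is compact, it is covered by finitely many relatively compact tubes $\cU_i$, with frames $a_i$, over a disc $\Delta$ around $s_0$. For $\delta>0$ and $r=1,2$, let $\cU_i^r$ be the set of points of $\tau^{-1}(\Delta)$ at distance more than $r\delta$ from $\tau^{-1}(\Delta)\setminus\cU_i$. Choose $\delta$ small and then shrink $\Delta$. We can arrange that the $\cU_i^2$ cover $\tau^{-1}(\Delta)$ and that all trajectories have diameter less than $\delta$.

Let $s\in\Delta$ be arbitrary and let $Y\to Z_s$ be proper and Poisson. By $(*)$ we get extensions $\cY_i\to\cU_i$. Let $\cU_{ij}$ be the union of the trajectories of $\cU_j$ which meet $\cU_i^1$. It is an $a_j$-tube, and
\[
\cU_i^2\cap\cU_j^2\subset\cU_{ij}\subset\cU_i\cap\cU_j .
\]
By $(*)$ there is a unique isomorphism of extensions $\phi_{ij}\colon\cY_j\to\cY_i$ over $\cU_{ij}$. The trajectories of $\cU_l$ meeting $\cU_i^2\cap\cU_j^2\cap\cU_l^2$ form a tube contained in $\cU_{ij}\cap\cU_{jl}\cap\cU_{il}$. Over this tube $\phi_{ij}\phi_{jl}=\phi_{il}$, again by $(*)$.

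Hence the restrictions of the $\cY_i$ to the $\cU_i^2$ glue to an extension over $\tau^{-1}(\Delta)$. It is separated and proper over $\tau^{-1}(\Delta)$, as these properties are local on the target. Any other extension is uniquely isomorphic to $\cY_i$ over $\cU_i$, compatibly with the $\phi_{ij}$. This gives uniqueness. The same argument works over any convex open subset of $\Delta$.

\medskip
{\em Step 3.} The disc $\Delta$ of Step 2 depends only on $\cZ$ and $s_0$, and not on $s$ or $Y$. Therefore extensions, and isomorphisms between them, continue uniquely along every path in $\C$. As $\C$ is simply connected, the proposition follows.
\end{proof}

In particular, a Poisson prime divisor in the central fibre of a smooth proper twistor family over $\C$ extends to a relative Cartier divisor, to which all $\xi_a$ are tangent.

\subsection{Results on surfaces}

The next lemma is the linear variation of periods, compare \cite{Hit}.

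\begin{lem}\label{linear}
Let $\cS\to\C$ be a proper twistor family of smooth connected surfaces with non-zero bracket. Let $\gamma\in H^2_c(S_0\setminus C_0,\Z)$, and let $p(s)$ be the period on $S_s$ of the class obtained from $\gamma$ by \eqref{eq:triv}. Then
\[
p(s)=p(0)-2\pi i\,s\int_{S_0}\gamma\wedge c_1(\cN).
\]
\end{lem}

\begin{proof}
We work on the open set where the bracket does not vanish. For a frame $a$, let $\sigma_a$ be the holomorphic $2$-form which restricts to $\sigma$ on each fibre and has $\xi_a$ in its kernel. In the product coordinates given by $\xi_a$ it is pulled back from a fibre, so it is closed. On the fibres, the contraction of $\sigma$ with $\{u,\cdot\}$ is $-du$. Thus \eqref{eq:tw} gives
\[
\sigma_{ga}=\sigma_a-d\log g\wedge d\tau .
\]
Choose a smooth connection on $\cN$, with connection forms $\alpha_a$ and curvature $\Theta=d\alpha_a$. Since $\alpha_{ga}=\alpha_a+d\log g$, the form
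\[
\sigma_a+\alpha_a\wedge d\tau-\tau\Theta
\]
does not depend on $a$, and it is closed. Its restriction to the fibre over $s$ is $\sigma-s\Theta$, so the pairing of this class with $\gamma$ is constant. We conclude because $\Theta$ represents $-2\pi i\,c_1(\cN)$.
\end{proof}

In the following lemma the curve $C$ may be non-reduced or disconnected.

\begin{lem}\label{zero}
Let $S$ be a smooth projective surface with a non-zero Poisson bracket whose divisor $C$ is non-zero. Let $M$ be a nef line bundle with $M\not\equiv0$ and $M^2=0$. Suppose that $c_1(M)$ is the image of a class $\gamma\in H^2_c(S\setminus C,\Z)$ with period zero. Then there is a line bundle $M'$ with $c_1(M')=c_1(M)$ and $h^0(S,M')\geq2$. In particular, $S$ is covered by $M$-trivial curves.
\end{lem}

\begin{proof}
Let $j\colon S\setminus C\to S$ be the inclusion and let $\mathcal K=\ker(\ol_S^*\to\ol_C^*)$. The exponential map gives an exact sequence
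\[
0\to j_!\Z\to\ol_S(-C)\to\mathcal K\to1 .
\]
Multiplication by $\sigma$ identifies $\ol_S(-C)$ with $\ol_S(K_S)$. The induced map $H^2_c(S\setminus C,\Z)\to H^2(S,K_S)\simeq\C$ is the period, up to a non-zero constant. Hence $\gamma$ comes from $H^1(S,\mathcal K)$. We obtain a line bundle $M'$ with $c_1(M')=c_1(M)$ and $M'|_C\simeq\ol_C$.

Put $q=h^1(S,\ol_S)$. We claim that $h^1(C,\ol_C)=1+q$. Since $\omega_C$ is trivial, we may compute $h^0(C,\ol_C)$ instead. As $H^0(S,K_S)=0$, it is enough to show that the map $H^1(S,K_S)\to H^1(S,\ol_S)$ given by the Poisson bivector $\Pi$ is zero. Let $\omega$ be a K\"ahler form. Every class in $H^1(S,K_S)$ has the form $\alpha\wedge\omega$ with $\alpha\in H^0(S,\Omega^1_S)$. Pointwise, $\Pi(\alpha\wedge\omega)\wedge\alpha'\wedge\omega$ is a constant multiple of $\Pi(\alpha\wedge\alpha')\,\omega^2$. This vanishes because $\alpha\wedge\alpha'\in H^0(S,K_S)$. The claim follows by Serre duality.

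Since $M'$ is nef and not numerically trivial, $H^2(S,M'+K_S)=0$ and $H^2(S,M')=0$. Thus $H^1(S,M')\to H^1(C,\ol_C)$ is surjective. Riemann--Roch gives $\chi(M')=1-q$, so
\[
h^0(S,M')=1-q+h^1(S,M')\geq2 .
\]
The curves in the mobile part of $|M'|$ are $M$-trivial, since $M$ is nef and $M\cdot M'=0$.
\end{proof}

\subsection{Results on threefolds}

\begin{lem}\label{criterion}
Let $X$ be a smooth projective rationally connected threefold with $-K_X$ nef. If $X$ contains uncountably many irreducible surfaces covered by $K_X$-trivial curves, then $-K_X$ is semi-ample.
\end{lem}

\begin{proof}
Otherwise the nef dimension of $-K_X$ is $3$ by Theorem \ref{BP}. Then the $K_X$-trivial curves lie in a countable union of proper subvarieties, and such a union contains only countably many irreducible surfaces.
\end{proof}

Recall that two smooth projective varieties are \emph{$K$-equivalent} if their canonical divisors have the same pull-back to a common resolution. Nefness and semi-ampleness of the anticanonical divisor are invariant under $K$-equivalence.

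\begin{lem}\label{flopback}
Let $\cX'\to\C$ be a proper twistor family of smooth connected threefolds with nef anticanonical divisor. Assume that it is projective over every bounded disc, and that every line bundle on $X'_0$ extends to $\cX'$. Let $X$ be a smooth projective threefold obtained from $X'_0$ by finitely many flops.

Then over every bounded disc $T$ centred at $0$ there is a smooth projective twistor family $\cX$ such that $X_0\simeq X$, and $X_\tau$ is $K$-equivalent to $X'_\tau$ for every $\tau\in T$. The birational maps $X'_\tau\dashrightarrow X_\tau$ preserve the brackets.
\end{lem}

\begin{proof}
{\em Step 1.} Flops of terminal threefolds extend to small deformations, compatibly with base change \cite[Theorem 11.10]{KM92}. So over a small disc $T_0$ around $0$ there is a smooth family $\cX^0$ with central fibre $X$, isomorphic to $\cX'$ outside sets of fibre dimension at most one.

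Let $H$ be ample on $X$. Let $\cH$ be an extension to $\cX'$ of the strict transform of $H$, and put $\cL=-K_{\cX'}$. The transform of $\cH$ on $\cX^0$ is ample near the central fibre, so $\cH$ is relatively big. Over a neighbourhood of $\overline T$, write $\cH$ as the sum of a relatively ample and an effective $\Q$-divisor. Since $\cL$ is relatively nef, for a small rational $\epsilon>0$ we find relatively big klt boundaries
\[
\Delta_1\sim_\Q\epsilon\cH+\cL,\qquad\Delta_2\sim_\Q\epsilon\cH+10\cL .
\]
Put $\cD=K_{\cX'}+\Delta_2\sim_\Q K_{\cX'}+\Delta_1+9\cL\sim_\Q\epsilon\cH+9\cL$. After shrinking $T_0$, the transform of $\cD$ on $\cX^0$ is relatively ample.

\medskip
{\em Step 2.} For a klt pair with relatively big boundary, projective over a neighbourhood of a closed disc, the MMP with scaling exists and terminates \cite[Theorem 1.7]{Fuj}. We run it for $\cD$ and obtain $\cX'\dashrightarrow\cX$, where $\cX$ is normal, relatively projective and $\Q$-factorial over $\overline T$, and $\cD$ is nef over $\overline T$.

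Each step is $\cL$-trivial. Indeed, as long as $\cL$ is nef and Cartier, a $\cD$-negative extremal ray is $(K+\Delta_1)$-negative. It is therefore spanned by a curve $\ell$ with $(K+\Delta_1)\cdot\ell\geq-8$ \cite[Section 9]{Fuj}, which forces $\cL\cdot\ell=0$. So $\cL$ descends along the contraction and remains nef and Cartier.

No divisor is contracted. Such a divisor would lie in the relative stable base locus of $\cD$ on $\cX'$. This locus contains no fibre, as the fibres are integral and principal. It contains no horizontal divisor either, since it has codimension at least two over $T_0$.

Over $T_0$, the spaces $\cX$ and $\cX^0$ are isomorphic in codimension one, and $\cD$ is nef on the first and ample on the second. Hence $\cX\dashrightarrow\cX^0$ is a small morphism. As $\cX^0$ is smooth, it is an isomorphism. Thus $X_0\simeq X$.

\medskip
{\em Step 3.} We show that $\cX\to T$ is smooth. By $\Q$-factoriality, the transform of $\cN^{\otimes r}$ is a line bundle on $\cX$ for some $r>0$. Let $a$ be a frame of it near a point $x\in\cX$. Where $\cX$ and $\cX'$ are isomorphic, the vector field $\xi_{a^{1/r}}$ is defined; by \eqref{eq:tw} it does not depend on the local choice of the root. By normality it extends to a vector field $\xi$ near $x$ with $\xi(\tau)=1$.

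So $\cX$ is locally the product of a fibre and a disc. The set of $\tau$ with $X_\tau$ singular is therefore open. It is also closed and does not contain $0$, so it is empty. The twistor structure extends to $\cX$ by Hartogs' theorem. Finally, $\cX'\dashrightarrow\cX$ is small and crepant, so it restricts to a $K$-equivalence on each fibre.
\end{proof}

\subsection{General setup}

By Theorem \ref{Xie}, flops reduce us to the following situation.

\begin{set}\label{setup}
Let $X$ be a smooth projective rationally connected threefold such that $L\coloneqq-K_X$ is nef and not semi-ample. Put $A=\Fix|L|$. Assume that $L\sim A+kF$, where $k\geq2$ and $|F|$ is a pencil with members $F_b$, defining $f\colon X\dashrightarrow\pr^1$, and that we are in one of two cases:
\begin{enumerate}[label=\normalfont(\Roman*)]
\item $A=0$ and $k=2$, as in Theorem \ref{Xie}{\rm(i)};
\item $A\neq0$ and $f$ is a fibration, as in Theorem \ref{Xie}{\rm(ii)}.
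\end{enumerate}
For $b\in\pr^1$, let $\mu_b$ be the largest number with $A-\mu_bF_b\geq0$, and put $G=A-\sum_b\mu_bF_b$. Let $B$ be the base locus of $|F|$ in case {\rm(I)}, and let $B=\Supp G$ in case {\rm(II)}.
\end{set}

We have $0\leq\mu_b<1$ because $A$ is fixed. In both cases $L^2\cdot F=0$ and $L\cdot F\not\equiv0$, and $f$ is a morphism outside $B$. If $F_1$ and $F_2$ are distinct members of the pencil and $k'=k+\sum\mu_b$, then
\begin{equation}\label{eq:B}
L\sim_\Q G+k'F_i,\qquad B=\Supp(G+k'F_1)\cap\Supp(G+k'F_2).
\end{equation}

\section{Deformation result}\label{sec:RC}

In this section we prove Theorem \ref{mainRC}.

\subsection{Structure of the base locus}

\begin{prop}\label{trivialB}
In Setup \ref{setup}, there are integers $m>0$ and $m'\geq0$, with $m'=0$ in case {\rm(I)}, such that $c_1(mL-m'F)$ restricts to zero in $H^2(B,\Z)$.
\end{prop}

\begin{proof}
A numerically trivial line bundle on a projective scheme has a power which is algebraically equivalent to zero \cite[Corollary 1.4.38]{Laz}. So it is enough to find a rational number $\lambda\geq0$, zero in case (I), with $(L-\lambda F)|_B\equiv0$.

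In case (I), $B$ is a curve, $L$ is nef and $L\cdot F^2=0$, so $\lambda=0$ works. In case (II) with $F$ non-rational, $\lambda=0$ works by Theorem \ref{Xie}(iii). From now on we are in case (II) and $F$ is rational.

\medskip
{\em Step 1.} We show that $L$ is numerically trivial on each vertical component of $B$.

Fix a fibre $F_b=\sum n_jP_j$. Let $Q$ be the union of the $P_j$ not contained in $B$, and put $R=B\cap F_b$. Then $Q\neq\emptyset$ by the definition of $G$, and $R\neq\emptyset$ because $A$ has a horizontal component. As $F_b$ is connected, $Q\cap R\neq\emptyset$.

Since $L$ is nef and $L^2\cdot F=0$, we have $L^2\cdot P_j=0$ for all $j$. For $P_j\subset Q$, the class $L|_{P_j}$ is represented by the effective divisor $G|_{P_j}$, whose support is $P_j\cap B$. Therefore $L$ has degree zero on every curve in $Q\cap R$. This set has dimension at most one, so $c_1(L)$ vanishes in $H^2(Q\cap R,\Z)$. By Mayer--Vietoris there is a class $\beta\in H^2(F_b,\Z)$ with
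\[
\beta|_Q=c_1(L)|_Q,\qquad\beta|_R=0 .
\]
Extend $\beta$ to a neighbourhood of $F_b$ which retracts onto it, and let $\beta_F\in H^2(F,\Z)=\Pic(F)$ be its restriction to a nearby general fibre. In the homology of this neighbourhood $[F]=\sum n_j[P_j]$. Hence
\[
\beta_F^2=\beta_F\cdot L|_F=\sum_{P_j\subset Q}n_j\,L^2\cdot P_j=0 .
\]
By the Hodge index theorem, $\beta_F=c\,L|_F$ for some $c\in\Q$. The rational surface $F$ has $K_F^2=0$, so it contains a $(-1)$-curve. Intersecting with this curve shows that $c\in\Z$. On the other hand, for $H$ ample on $X$,
\[
c\,(H\cdot L\cdot F)=\sum_{P_j\subset Q}n_j\,H\cdot L\cdot P_j\leq\sum_jn_j\,H\cdot L\cdot P_j=H\cdot L\cdot F .
\]
The first sum is positive, because $Q$ meets $B$. Thus $c=1$, and $H\cdot L\cdot P_j=0$ for every $P_j\subset B$. As $L$ is nef, $L|_{P_j}\equiv0$ for these components.

\medskip
{\em Step 2.} Let $A_i$ be a horizontal component of $B$. From $L\cdot F\cdot A=L^2\cdot F=0$ we get $L\cdot F\cdot A_i=0$. The Hodge index theorem on a resolution of $A_i$ gives $L|_{A_i}\equiv\lambda_iF|_{A_i}$ with $\lambda_i\in\Q_{\geq0}$. If $A_i\cap A_j$ contains a horizontal curve, then $\lambda_i=\lambda_j$. The curve $A|_F\in|{-}K_F|$ is connected, since $H^1(F,K_F)=0$. So all $\lambda_i$ are equal to one number $\lambda$. By Step 1, $(L-\lambda F)|_B\equiv0$.
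\end{proof}

By the proposition we can fix a class
\[
\gamma\in H^2(X,B;\Z)=H^2_c(X\setminus B,\Z)
\]
whose image in $H^2(X,\Z)$ is $c_1(mL-m'F)$.

\subsection{The Poisson structure}

For a general member $F$ of the pencil, let $S$ be the minimal resolution of the normalisation of $F$, and let $\nu\colon S\to X$ be the induced map. The class $\nu^*\gamma$ has compact support in $S\setminus\nu^{-1}(B)$. Its image in $H^2(S,\Z)$ is $c_1(\nu^*(mL))$, because $m'=0$ in case (I) and $\ol_X(F)$ is trivial on $F$ in case (II).

\begin{prop}\label{poisson}
In Setup \ref{setup}, there is a non-zero Poisson bracket on $X$ of the form
\begin{equation}\label{eq:bracket}
\{u,w\}=\frac{du\wedge dw\wedge f^*\theta}{\Omega},
\end{equation}
where $\Omega$ is a rational $3$-form on $X$ and $\theta$ is a rational $1$-form on $\pr^1$, with the following properties.
\begin{enumerate}[label=\normalfont(\roman*)]
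\item The components of $A$ and of the members of $|F|$ are Poisson.
\item For general $F$, the surface $S$ has a non-zero bracket for which $\nu$ is Poisson. Its divisor $C$ is non-zero and is supported in $\nu^{-1}(B)$.
\item For general $F$, the period of $\nu^*\gamma$ is equal to $1$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a coordinate $t$ on $\pr^1$ such that $F_\infty$ is a general member. Let $\Omega$ be a rational $3$-form with divisor $-A-kF_\infty$. Put $e_\infty=k$. For $b\neq\infty$, put $e_b=1$ if $\mu_b>0$, and $e_b=0$ otherwise. Call a rational $1$-form on $\pr^1$ \emph{admissible} if it has a pole of order at most $e_b$ at each $b$. Since $k\geq2$, the form $dt$ is admissible.

\medskip
{\em Step 1.} We show that each non-zero admissible $\theta$ defines a bracket satisfying (i) and (ii).

The form $f^*\theta$ has a pole of order at most $k$ along $F_\infty$. Its other poles are simple, and lie along components of fibres with $\mu_b>0$; these are components of $A$. So \eqref{eq:bracket} is regular in codimension one, hence everywhere. On a dense open set it is the bracket of a family of symplectic surfaces, so it satisfies the Jacobi identity. We have $\{f^*t,\cdot\}=0$, and the bracket vanishes along the horizontal components of $A$. This proves (i).

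Let $F=F_b$ be general. It is smooth outside $B$. Its symplectic form $\sigma=\Omega/f^*\theta$ is a constant multiple of the residue of $\Omega/(t-b)$, a form with divisor $-F-A-(k-1)F_\infty$. Since $F$ is Gorenstein, we have $K_S=\nu^*K_F-E$, where $E\geq0$ lies over the singular locus of $F$. Hence the divisor of $\sigma$ on $S$ is $-C$, with
\[
C=\nu^*\big(A+(k-1)F_\infty\big)+E .
\]
This is effective and supported in $\nu^{-1}(B)$. It is non-zero because $\nu^*L\not\equiv0$ and $k\geq2$. This proves (ii).

\medskip
{\em Step 2.} We now choose $\theta$. Represent $\gamma$ by a closed $2$-form with compact support in $X\setminus B$. Let $z$ be a coordinate centred at $b$ on a small disc $U\subset\pr^1$. Since $\mu_b<1$, the form $z^{e_b}\Omega$ is holomorphic on $f^{-1}(U)\setminus B$. The $5$-form $\gamma\wedge z^{e_b}\Omega$ is then closed, of type $(3,2)$, and its support is proper over $U$. Its direct image is a closed current of type $(1,0)$ on $U$, that is, a holomorphic $1$-form. It follows that
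\[
\theta\coloneqq\Big(\int_{F_t}\gamma\wedge\frac{\Omega}{dt}\Big)\,dt,
\]
defined at first for general $t$, extends to an admissible form on $\pr^1$.

Suppose that $\theta=0$. For the bracket defined by $dt$, the period of $\nu^*\gamma$ is then zero on every general member. By Lemma \ref{zero}, applied to $M=\nu^*(mL)$, these members are covered by $L$-trivial curves. Lemma \ref{criterion} shows that $L$ is semi-ample, a contradiction.

So $\theta\neq0$. For the bracket defined by $\theta$, the period is $\int_F\gamma\wedge(\Omega/f^*\theta)=1$.
\end{proof}

\subsection{Running the Minimal Model Program}

We next look for a contraction onto a variety to which Lemma \ref{product} applies.

\begin{prop}\label{contraction}
In Setup \ref{setup}, after finitely many flops which preserve the setup, there are a morphism $h\colon X\to Z$ to a normal projective variety and a line bundle $N$ on $Z$ such that
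\[
Rh_*\ol_X=\ol_Z,\qquad L\cdot F\cdot h^*N\neq0,
\]
and one of the following holds:
\begin{enumerate}[label=\normalfont(\alph*)]
\item $Z$ is smooth and $N=\ol_Z(K_Z)$;
\item $Z$ is a surface and $f$ factors through $h$.
\end{enumerate}
\end{prop}

\begin{proof}
{\bf Case (I).} Here $L\sim2F$, and we use the list in Theorem \ref{Xie}(i). If $h\colon X\to Z=\pr^1$ is a quadric fibration, then $L^2\cdot h^*K_Z=-16$. If $h\colon X\to Z$ is the blow-up of a point, with exceptional divisor $E$, then $L^2\cdot h^*K_Z=L^2\cdot(K_X-2E)=-8$. If $\varphi\colon X\to Y$ is a $\pr^1$-bundle, choose a birational morphism $g\colon Y\to Z$ onto $\pr^2$ or a Hirzebruch surface, and put $h=g\circ\varphi$. Since $\varphi_*(K_X^2)\equiv-4K_Y$, we get $L^2\cdot h^*K_Z=-4K_Z^2\neq0$. In all three cases $Rh_*\ol_X=\ol_Z$ and (a) holds.

\medskip
{\bf Case (II).} Let $D$ be an effective divisor which is not $f$-nef. Then $\overline{\NE}(X/\pr^1)$ has a $D$-negative extremal ray. As $L$ is nef, this ray is $(K_X+\epsilon D)$-negative for every $\epsilon>0$, so it can be contracted. If the contraction is small, the ray is $K_X$-trivial by Mori's classification \cite{Mor}, and we flop it. The result is smooth \cite[Theorem 2.4]{Kol} and again satisfies Setup \ref{setup}, with the same generic fibre. Any sequence of such flops terminates \cite[Corollary 6.19]{KM}.

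The generic fibre $F_\eta$ of $f$ is a smooth surface over $\C(t)$. Its canonical divisor is not nef and has square zero. It therefore has a Mori contraction which is either birational or onto a curve.

Suppose first that it is birational, and let $E\subset X$ be the closure of the exceptional curve. We apply the above to $D=E$. This divisor never becomes $f$-nef, so after finitely many flops we reach an extremal contraction $h\colon X\to Z$ over $\pr^1$ which is not small. All contracted curves lie in $E$, so $h$ contracts $E$ onto a curve dominating $\pr^1$. In particular $h$ contracts $E|_{F_\eta}$, and is $K_X$-negative. By \cite{Mor}, $Z$ is smooth and $h$ is the blow-up of a smooth curve. Then
\[
L\cdot F\cdot h^*K_Z=L\cdot F\cdot(K_X-E)=-L\cdot F\cdot E<0,
\]
and (a) holds.

Suppose now that the contraction maps $F_\eta$ onto a curve $W$. A non-constant rational function on $W$ defines a pencil on $X$ without fixed divisor; let $D$ be a general member. As $D$ is mobile, every $D$-negative extremal contraction is small. So after finitely many flops $D$ is $f$-nef. Since $L\cdot F\cdot D>0$, the divisor $D-K_X$ is $f$-nef and $f$-big. By the base-point-free theorem, $D$ defines a morphism with connected fibres $h\colon X\to Z$ onto a normal projective surface over $\pr^1$ with generic fibre $W$. The divisor $-K_X$ is $h$-nef and $h$-big, so $Rh_*\ol_X=\ol_Z$ by Kawamata--Viehweg vanishing. Any ample $N$ on $Z$ satisfies $L\cdot F\cdot h^*N>0$, and (b) holds.
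\end{proof}

\subsection{The deformation}

\begin{proof}[Proof of Theorem \ref{mainRC}]
In Steps 1--3 we assume that $X$ satisfies Setup \ref{setup} and has a morphism $h\colon X\to Z$ as in Proposition \ref{contraction}. Put $d=L\cdot F\cdot h^*N\neq0$, and give $X$ the bracket of Proposition \ref{poisson}.

\medskip
{\em Step 1.} We construct a family over $\C$.

The bracket descends to $Z$. In case (b) of Proposition \ref{contraction} the bracket on $Z$ is zero, because the numerator in \eqref{eq:bracket} is then a $3$-form pulled back from a surface. So in both cases Lemma \ref{product} makes $Z\times\C$ a twistor family. By Proposition \ref{lift}, $h$ extends to a proper morphism of twistor families
\[
h\colon\cX\to Z\times\C .
\]
Locally on $Z\times\C$ this is a product with a disc. Hence $\cX\to\C$ is smooth and $Rh_*\ol_\cX=\ol_{Z\times\C}$. For $i>0$ we have $H^i(Z,\ol_Z)=H^i(X,\ol_X)=0$, and therefore $H^i(\cX,\ol_\cX)=0$. Thus
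\[
\Pic(\cX)\simeq H^2(\cX,\Z)\simeq H^2(X,\Z)\simeq\Pic(X).
\]
Extend an ample line bundle from $X$ to $\cX$. Ampleness is a numerical property. So, by the local product structure, the set of $\tau$ for which the extension is ample on all fibres of $X_\tau\to Z$ is open and closed. It is therefore $h$-ample, and $\cX$ is projective over every bounded disc. All fibres $X_\tau$ are rationally connected \cite{KMM}.

\medskip
{\em Step 2.} We show that $L_\tau\coloneqq-K_{X_\tau}$ is nef for every $\tau$.

Let $F_1$ and $F_2$ be two general members of the pencil. By Propositions \ref{poisson}(i) and \ref{lift}, the components of $G$, $F_1$ and $F_2$ extend to relative divisors on $\cX$. We obtain effective $\Q$-divisors $G_\tau$, $F_{1,\tau}$ and $F_{2,\tau}$ on $X_\tau$. Their supports and classes correspond to those of $G$, $F_1$ and $F_2$ under the diffeomorphism $\Phi_\tau$ of \eqref{eq:triv}. By \eqref{eq:B}, the two divisors $G_\tau+k'F_{i,\tau}$ are numerically equivalent to $L_\tau$, and their supports meet in $B_\tau=\Phi_\tau(B)$.

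Let $\ell\subset X_\tau$ be an irreducible curve. If $\ell\not\subset B_\tau$, then one of these two divisors does not contain $\ell$, so $L_\tau\cdot\ell\geq0$. If $\ell\subset B_\tau$, then Proposition \ref{trivialB}, transported by $\Phi_\tau$, gives
\[
m\,L_\tau\cdot\ell=m'\,F_{1,\tau}\cdot\ell .
\]
In case (I) we have $m'=0$. In case (II) the divisors $F_{1,\tau}$ and $F_{2,\tau}$ are disjoint and numerically equivalent, hence nef. In both cases $L_\tau\cdot\ell\geq0$.

\medskip
{\em Step 3.} We show that $L_{\tau_0}$ is semi-ample for
\[
\tau_0=\frac1{2\pi i\,md}.
\]

Let $F$ be a general member of the pencil. By Propositions \ref{poisson}(ii) and \ref{lift}, $\nu\colon S\to X$ extends to a proper morphism of twistor families $\nu\colon\cS\to\cX$. Each $S_\tau$ is a smooth compact surface, and is generically finite over its image $\Phi_\tau(F)\subset X_\tau$. So $S_\tau$ is a smooth Moishezon surface, hence projective. By Proposition \ref{poisson}(iii) and Lemma \ref{linear}, the period on $S_\tau$ of the class obtained from $\nu^*\gamma$ is
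\[
1-2\pi i\,\tau\,\big(\nu^*(mL)\cdot\nu^*h^*N\big)=1-2\pi i\,md\,\tau .
\]
It vanishes at $\tau_0$, and $\tau_0$ does not depend on $F$.

The line bundle $M=\nu^*(mL_{\tau_0})$ on $S_{\tau_0}$ is nef by Step 2. The other assumptions of Lemma \ref{zero} hold at $\tau=0$ and are preserved by \eqref{eq:triv}. Hence the surface $\Phi_{\tau_0}(F)$ is covered by $L_{\tau_0}$-trivial curves. As $F$ varies we get uncountably many distinct surfaces, so $L_{\tau_0}$ is semi-ample by Lemma \ref{criterion}. Its numerical dimension is that of $L$, namely $2$. It therefore defines a fibration onto a surface whose general fibre is a curve of genus one.

\medskip
{\em Step 4.} Let $X$ be any threefold as in the theorem. By Theorem \ref{Xie} and Proposition \ref{contraction}, finitely many flops lead to a threefold $X'$ to which Steps 1--3 apply. The resulting family $\cX'\to\C$ satisfies the assumptions of Lemma \ref{flopback}. We apply that lemma to a disc $T$ containing $\tau_0$, and obtain the required family with central fibre $X$.
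\end{proof}

\section{Threefolds which are not rationally connected}\label{sec:nonRC}

It remains to treat flat bundles whose fibre has dimension at most two. We first make the monodromy finite, and then deform the fibre equivariantly.

\begin{lem}\label{monodromy}
Let $\Gamma$ be a finitely generated virtually abelian group, and let $\rho$ be a homomorphism from $\Gamma$ to a linear algebraic group. There is a holomorphic family of homomorphisms $(\rho_s)_{s\in\C}$ to the same group such that $\rho_0=\rho$ and $\rho_1$ has finite image.
\end{lem}

\begin{proof}
Let $H$ be the identity component of the Zariski closure of $\rho(\Gamma)$. It is commutative; let $\mathfrak h$ be its Lie algebra. Choose a free abelian normal subgroup $\Gamma_0\subset\Gamma$ of finite index $r$ with $\rho(\Gamma_0)\subset H$. Then $\Gamma/\Gamma_0$ acts on $\Gamma_0$ and on $\mathfrak h$ by conjugation.

Lift $\rho|_{\Gamma_0}$ to a homomorphism $\Gamma_0\to\mathfrak h$, and let $\lambda$ be the average of this lift under $\Gamma/\Gamma_0$. Then $\lambda$ is equivariant and $\exp(r\lambda(x))=\rho(x)^r$ for $x\in\Gamma_0$. Since $H^1(\Gamma,\mathfrak h)\simeq\Hom(\Gamma_0,\mathfrak h)^{\Gamma/\Gamma_0}$, the map $\lambda$ extends to a cocycle $z\colon\Gamma\to\mathfrak h$. The formula
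\[
\rho_s(g)=\exp(-s\,z(g))\,\rho(g)
\]
defines homomorphisms. The group $\rho_1(\Gamma_0)$ is finitely generated, abelian and killed by $r$, so it is finite.
\end{proof}

\begin{lem}\label{surface}
Let $V$ be a smooth projective rational surface with $-K_V$ nef, and let $\Lambda$ be a finite group acting on $V$. There is a smooth proper family $\mathcal V\to\C$ of projective surfaces with a fibrewise action of $\Lambda$, such that $V_0\simeq V$ equivariantly and some fibre has semi-ample anticanonical divisor.
\end{lem}

\begin{proof}
We may assume that $-K_V$ is not semi-ample, so that $K_V^2=0$. On a rational surface with $-K$ nef and $K^2=0$, the divisor $-K$ is semi-ample as soon as one of its multiples has two independent sections. With Riemann--Roch, this shows that $V$ has a non-zero Poisson bracket, unique up to a scalar.

The divisor $K_V$ has degree zero on every component of the curve $C$ of this bracket. So $c_1(V)$ lifts to $H^2_c(V\setminus C,\Z)$. Summing over $\Lambda$, we get an invariant class $\gamma$ lifting $|\Lambda|\,c_1(V)$. Its period is non-zero by Lemma \ref{zero}. The group $\Lambda$ acts on $\sigma$ by a character and preserves this period, so it preserves the bracket.

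Let $h\colon V\to Z$ be a $\Lambda$-equivariant Mori contraction. Either $Z$ is a smooth surface and $K_V\cdot h^*K_Z=K_Z^2>0$, or $Z=\pr^1$ and $K_V\cdot h^*K_Z=4$. Let $\mathcal V\to Z\times\C$ be the lift of the twistor family of Lemma \ref{product} with $N=\ol_Z(K_Z)$. By the uniqueness in Proposition \ref{lift}, $\Lambda$ acts on $\mathcal V$.

Each $V_\tau$ is a blow-up of $Z$ or a conic bundle over $Z$, so it is a projective rational surface. Its anticanonical divisor $C_\tau$ has degree zero on each of its own components, so it is nef. By Lemma \ref{linear}, the period of $\gamma$ is a non-constant affine function of $\tau$. Where it vanishes, $-K_{V_\tau}$ is semi-ample by Lemma \ref{zero}.
\end{proof}

\begin{prop}\label{flat}
Let $Y$ be a compact K\"ahler manifold with $c_1(Y)=0$, with universal cover $\widetilde Y$ and fundamental group $\Gamma$. Let $V$ be a rationally connected projective manifold of dimension at most two with $-K_V$ nef, and let $\rho\colon\Gamma\to\Aut(V)$ be a homomorphism such that $X=(\widetilde Y\times V)/\Gamma$ is K\"ahler.

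Then $X$ is deformation equivalent, through K\"ahler manifolds, to a manifold with semi-ample anticanonical bundle. If $X$ is projective, so are all members of the deformations.
\end{prop}

\begin{proof}
By the Beauville--Bogomolov decomposition \cite{Bea}, $\Gamma$ is virtually abelian and $K_Y$ is torsion. If $X$ is projective, then $Y$ is Moishezon and K\"ahler, hence projective.

A K\"ahler class on $X$ restricts to a $\Gamma$-invariant K\"ahler class on $V$. The invariant classes form a rational subspace of $H^2(V,\mathbb R)=\Pic(V)\otimes\mathbb R$. So $\Gamma$ preserves the class of a very ample line bundle. The stabiliser of this class in $\Aut(V)$ is a linear algebraic group, and a power of the line bundle is linearised for it.

Apply Lemma \ref{monodromy} to this group. The quotients $X_s=(\widetilde Y\times V)/\Gamma$ defined by the $\rho_s$ form a smooth proper family over $\C$. Each $X_s$ has a line bundle which is ample over $Y$. So $X_s$ is K\"ahler, and it is projective if $Y$ is.

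We may therefore assume that $\Lambda=\rho(\Gamma)$ is finite. Then $X=(Y'\times V)/\Lambda$, where $Y'\to Y$ is an \'etale Galois cover with group $\Lambda$. If $-K_V$ is semi-ample, so is $-K_X$. Otherwise $V$ is a rational surface. Let $\mathcal V$ be the family of Lemma \ref{surface}. Then $(Y'\times\mathcal V)/\Lambda\to\C$ is a smooth proper family of the required kind, and one of its fibres has semi-ample anticanonical bundle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \cite[Theorem 1.2]{MW}, which extends \cite{CH}, $X$ has a locally constant fibration over a compact K\"ahler manifold $Y$ with $c_1(Y)=0$ and with rationally connected fibre $V$. This means that $X=(\widetilde Y\times V)/\pi_1(Y)$ for an action of $\pi_1(Y)$ on $V$. The divisor $-K_V=-K_X|_V$ is nef. If $\dim V\leq2$, we apply Proposition \ref{flat}. If $\dim V=3$, then $X$ is rationally connected and projective. In that case either $-K_X$ is already semi-ample, or Theorem \ref{mainRC} applies.
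\end{proof}

\end{document}
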